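\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Fillings of immersed $k$-convex hypersurfaces]{Fillings of immersed $k$-convex hypersurfaces in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed, immersed hypersurfaces of dimension $n$ whose principal curvatures satisfy $\lambda_1+\hdots+\lambda_k > k\kappa$ for some $k \leq n-1$ and some $\kappa \geq 0$. We show that such a hypersurface bounds an immersed handlebody with handles of index at most $k-1$, provided that the ambient manifold is complete and its $k$-Ricci curvature is at least $-k\kappa^2$. This extends the topological conclusion of the Brendle-Huisken flow from embedded two-convex hypersurfaces to immersed hypersurfaces, and to every $k \leq n-1$. The statement is false for $k=n$.

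As a consequence, every closed, connected, immersed hypersurface in $\mathbb{R}^{n+1}$ with constant scalar curvature is a round sphere. This answers a question of Yau in all dimensions. The same conclusion holds for the higher mean curvatures, and also in hyperbolic space and the open hemisphere.

The proof rests on a chord-arc estimate for the region swept out by the parallel hypersurfaces. This estimate remains uniform past focal points, and it determines which sheets of the moving hypersurface merge and which pass through each other.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected manifold of dimension $n \geq 2$, and let $F: M \to X$ be an immersion into a Riemannian manifold $(X,g)$ of dimension $n+1$, equipped with a unit normal field $\nu$. We write $h$ for the second fundamental form, $\lambda_1 \leq \hdots \leq \lambda_n$ for its eigenvalues, and $H$ for their sum. Signs are chosen so that a round sphere with its outward normal has $\lambda_1>0$. The immersion is called $k$-convex if $\lambda_1+\hdots+\lambda_k>0$.

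A \textit{filling} of $F$ is a compact manifold $N$ with $\partial N = M$, together with an immersion $\phi: N \to X$ which extends $F$ and has $\nu$ as its outward normal. A $(k-1)$-handlebody is a compact manifold built from handles of index at most $k-1$. Our main result is the following:

\begin{theorem}
\label{main}
Let $1 \leq k \leq n-1$ and $\kappa \geq 0$. Assume that $X$ is complete and that
\[\sum_{i=1}^k \overline{R}(e_i,e_0,e_i,e_0) \geq -k\kappa^2\]
for all orthonormal vectors $e_0,\hdots,e_k$. If $\lambda_1+\hdots+\lambda_k > k\kappa$, then $F$ has a filling, and this filling is a $(k-1)$-handlebody.
\end{theorem}

Both hypotheses are sharp. The constant mean curvature immersions of Wente \cite{Wente} and Hsiang \cite{Hsiang} have no filling by Alexandrov's theorem \cite{Alexandrov}, so the case $k=n$ fails in $\mathbb{R}^{n+1}$ for every $n$. A cross-section of a hyperbolic cusp satisfies $\lambda_1+\hdots+\lambda_k > k\kappa$ for every $\kappa<1$, and it has no filling either.

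The curvature assumption can be traded for the existence of a suitable function on $X$. The next result applies, for instance, to Cartan-Hadamard manifolds and to the open hemisphere.

\begin{theorem}
\label{main.2}
Let $1 \leq k \leq n-1$. Assume that there is a smooth proper function $\psi: X \to [0,\infty)$ whose Hessian has positive trace on every $k$-plane. Then every $k$-convex immersion $F: M \to X$ has a filling, and this filling is a $(k-1)$-handlebody.
\end{theorem}

For $k=1$ and $X=\mathbb{R}^{n+1}$, Theorem \ref{main} is Hadamard's theorem on locally convex hypersurfaces. The case $k=1$, $\kappa=0$ is due to Gromov and Eschenburg \cite{Eschenburg}, and Andrews \cite{Andrews} treated $k=1$, $\kappa \geq 0$ by means of a fully nonlinear flow. For $k=2$ and $X=\mathbb{R}^{n+1}$, the filling is produced by the mean curvature flow with surgery of Huisken and Sinestrari \cite{Huisken-Sinestrari}. Brendle and Huisken \cite{Brendle-Huisken} constructed a fully nonlinear flow with surgery for $k=2$ in Riemannian manifolds, and the hypotheses of Theorem \ref{main} are modeled on theirs. Their estimates require the hypersurface to be embedded, as does the recent flow with surgery of Sz\'ekelyhidi \cite{Szekelyhidi} for mean convex hypersurfaces in $\mathbb{R}^{n+1}$. Gromov \cite{Gromov} also showed, by slicing with hyperplanes, that a closed hypersurface in $\mathbb{R}^{n+1}$ has a filling if more than $\frac{n+1}{2}$ of its principal curvatures are positive at each point.

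The essential point in Theorems \ref{main} and \ref{main.2} is the existence of the filling. Once a filling is given, its handle structure follows from the Morse theoretic arguments of Sha \cite{Sha1} and Wu \cite{Wu}. In Euclidean space, we obtain a complete topological classification:

\begin{corollary}
\label{classification}
Let $1 \leq k \leq n-1$. A closed, connected $n$-manifold admits a $k$-convex immersion into $\mathbb{R}^{n+1}$ if and only if it is the boundary of a parallelizable $(k-1)$-handlebody.
\end{corollary}

The borderline case $k=n-1$ is of special interest, because it includes every closed hypersurface in $\mathbb{R}^{n+1}$ with positive scalar curvature. Let $H_j$ denote the $j$-th elementary symmetric polynomial of the principal curvatures, divided by $\binom{n}{j}$.

\begin{theorem}
\label{rigidity}
Let $X$ be Euclidean space, hyperbolic space, or an open hemisphere of dimension $n+1$, and let $2 \leq j \leq n$. A closed, connected, immersed hypersurface in $X$ with constant $H_j$ is a geodesic sphere. In particular, every closed, connected, immersed hypersurface in $\mathbb{R}^{n+1}$ with constant scalar curvature is a round sphere.
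\end{theorem}

The last statement answers Problem 31 in Yau's list \cite{Yau}. Cheng and Yau \cite{Cheng-Yau} proved it for hypersurfaces with nonnegative sectional curvature. For embedded hypersurfaces, Theorem \ref{rigidity} is due to Ros \cite{Ros1},\cite{Ros2}, Korevaar \cite{Korevaar}, and Montiel and Ros \cite{Montiel-Ros}. The method of Ros applies whenever there is a filling. F.~Li \cite{Li} recently combined it with \cite{Huisken-Sinestrari} to settle the case of immersed hypersurfaces in $\mathbb{R}^4$. To our knowledge, Yau's question was open for $n \geq 4$. In view of \cite{Wente} and \cite{Hsiang}, the assumption $j \geq 2$ cannot be dropped.

Let us outline the proof of Theorem \ref{main}. We do not use a parabolic flow. Instead, as in \cite{Eschenburg}, we move the hypersurface inward with unit speed. The region swept out is recorded as an abstract manifold $N$ with an immersion $\phi: N \to X$. The moving front develops corners, and different parts of it run into each other. In the embedded case, such parts always merge. In the immersed case, some must merge while others must pass through each other, and the difficulty is to make this choice consistently. We do so by proving the chord-arc estimate
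\[\dist_N(p,q) \leq C \, \dist_X(\phi(p),\phi(q))^{\frac{1}{2}}\]
for points $p,q$ near the front whose distance in $N$ is below a fixed threshold. Hence, two points with nearby images are either very close in $N$, or else a definite distance apart. We merge them in the first case only. This allows us to advance the front by a definite amount, and after finitely many steps it disappears.

To prove the chord-arc estimate, we cover $N$ by sheets. Each sheet projects diffeomorphically onto the outer side of a smooth piece of $k$-convex hypersurface with bounded curvature. For $k \leq n-1$, the outer sides of any two nearby pieces have a connected intersection, and the outer sides of any three have a common point. These two facts force the sheets to fit together without branching or spiraling. This is the only place where we need $k<n$.

Section \ref{basics} contains the setup, and the sheets are constructed in Section \ref{barriers}. Their intersections are analyzed in Section \ref{intersections}, and the chord-arc estimate is derived in Section \ref{chord.arc.section}. The filling is built in Section \ref{existence}. Section \ref{rigidity.section} contains the proof of Theorem \ref{rigidity}.

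\section{Basic properties}

\label{basics}

For a symmetric bilinear form $A$, let $\tr_k A$ denote the sum of its $k$ smallest eigenvalues. This is the minimum of the trace of $A$ over all $k$-planes. In particular, $\tr_k$ is superadditive. If $\tr_k A>0$, then $\tr_l A \geq \tr_k A$ for all $l \geq k$.

To prove Theorems \ref{main} and \ref{main.2} simultaneously, we let the speed of the front be a positive function $v$ on $X$. This amounts to working with the conformal metric $\hat{g} = v^{-2} g$, a device used by Brendle \cite{Brendle}. We put
\[\mathcal{R}(e,e_0) = \overline{R}(e,e_0,e,e_0) + v^{-1} \, D^2 v(e,e).\]
We will choose $v$ and sets $X_0 \subset X_1 \subset X$ such that
\begin{equation}
\label{curvature}
\sum_{i=1}^k \mathcal{R}(e_i,e_0) \geq -k\kappa^2 \quad \text{on $X_1$}
\end{equation}
for all $g$-orthonormal vectors $e_0,\hdots,e_k$.

In the setting of Theorem \ref{main}, we take $v=1$ and $X_0=X_1=X$.

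In the setting of Theorem \ref{main.2}, we take $\kappa=0$. We fix $c > \max_M \psi \circ F$, and put $X_0 = \{\psi \leq c\}$ and $X_1 = \{\psi \leq c+1\}$. Near $X_1$, we define $v = e^{A\psi}$. Since $v^{-1} D^2 v \geq A \, D^2 \psi$, the condition (\ref{curvature}) holds if $A$ is large. After modifying $g$ away from $X_1$, we may assume that $g$ is complete, and we extend $v$ so that it is constant outside a compact set. The modification is harmless, as the filling will lie in $X_0$.

In both settings, $\hat{g}$ is complete and uniformly equivalent to $g$, and we have $v=1$ or $\kappa=0$. Moreover, there is a constant $\delta>0$ such that
\begin{equation}
\label{convexity}
v^{-1} \, \tr_k h \geq k\kappa+\delta \quad \text{on $M$.}
\end{equation}
Lengths, distances, and geodesic balls will refer to $\hat{g}$. The derivative $D$ and the trace $\tr_k$ will refer to $g$. Geometric quantities associated with $\hat{g}$ carry a hat.

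For $x \in M$, let $\gamma_x$ be the unit speed $\hat{g}$-geodesic with $\gamma_x(0) = F(x)$ and $\gamma_x'(0) = -v\nu$. We fix $T_0>0$ so small that $(x,s) \mapsto \gamma_x(s)$ is an immersion of $M \times [-T_0,T_0]$ into $X_0$, and each slice $M \times \{s\}$ is $k$-convex.

\begin{definition}
A \textit{partial filling of depth $T$} consists of a Hausdorff manifold $N$ with $\partial N = M$ and an immersion $\phi: N \to X$ which extends $F$ and has $\nu$ as its outward normal. We equip $N$ with the pull-backs of $g$ and $\hat{g}$, and put $d = \dist_N(\cdot,M)$. We require that $d<T$ on $N$, and that $\{d \leq t\}$ is compact for each $t<T$.
\end{definition}

The collar $M \times [0,T_0)$ is a partial filling of depth $T_0$. In any partial filling, each point $p$ is joined to $M$ by a minimizing geodesic, which projects to $\gamma_x|_{[0,d(p)]}$ for some $x \in M$.

We next compute the second variation of length along $\gamma = \gamma_x|_{[0,t]}$. Let $E$ be a $\hat{g}$-parallel, $\hat{g}$-unit vector field perpendicular to $\gamma$. Then $e = v^{-1} E$ and $\nu = -v^{-1} \gamma'$ are $g$-orthonormal. A prime denotes differentiation along $\gamma$. Any hypersurface through $\gamma(s)$ with normal $\nu$ satisfies
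\begin{equation}
\label{conformal.h}
\hat{h}(E,E) = v \, h(e,e) + \frac{v'}{v}.
\end{equation}
The formula for the sectional curvature of a conformal metric gives
\[\hat{R}(E,\gamma',E,\gamma') = v^2 \, \mathcal{R}(e,\nu) + v \, D^2 v(\nu,\nu) - |Dv|^2.\]
Since $\gamma$ is a $\hat{g}$-geodesic, we have $(v'/v)' = v \, D^2 v(\nu,\nu) - |Dv|^2 + (v'/v)^2$. Therefore,
\begin{equation}
\label{conformal.R}
\hat{R}(E,\gamma',E,\gamma') = v^2 \, \mathcal{R}(e,\nu) + \Big ( \frac{v'}{v} \Big )' - \Big ( \frac{v'}{v} \Big )^2.
\end{equation}

\begin{lemma}
\label{index.form}
Let $a$ be a smooth function on $[0,t]$, and let $W = a v^{-1} E$. The index form
\[I(W) = \int_0^t \big ( \hat{g}(W',W') - \hat{R}(W,\gamma',W,\gamma') \big ) \, ds - \hat{h}(W(0),W(0))\]
satisfies
\[I(W) = -\frac{a^2 \, h(e,e)}{v} \Big |_{s=0} + \int_0^t \Big ( \frac{a'^2}{v^2} - a^2 \, \mathcal{R}(e,\nu) \Big ) \, ds - \frac{a^2 v'}{v^3} \Big |_{s=t}.\]
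\end{lemma}

\textbf{Proof.}
By (\ref{conformal.R}), the integrand in the definition of $I(W)$ equals
\[\frac{a'^2}{v^2} - a^2 \, \mathcal{R}(e,\nu) - \Big ( \frac{a^2 v'}{v^3} \Big )'.\]
We integrate this, and apply (\ref{conformal.h}) at $s=0$. \\

\begin{proposition}
\label{depth}
Every partial filling with $\phi(N) \subset X_1$ satisfies $d \leq T_1$, where $T_1 = k \, \delta^{-1} \sup v^{-2}$.
\end{proposition}

\textbf{Proof.}
Consider a minimizing geodesic of length $t$ from $M$ to a point in $N$, and let $a(s) = (1-\frac{s}{t}) \, e^{-\kappa s}$. Since $a(t)=0$, we have $I(W) \geq 0$. Summing over $k$ orthonormal fields $E$, and using (\ref{curvature}) and (\ref{convexity}), we obtain
\[k\kappa+\delta \leq k \int_0^t (v^{-2} a'^2 + \kappa^2 a^2) \, ds = k\kappa + k \int_0^t v^{-2} \, (a'+\kappa a)^2 \, ds.\]
Here we have used that $v=1$ or $\kappa=0$. Since $|a'+\kappa a| \leq t^{-1}$, it follows that $t \leq T_1$. \\

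Thus, the images of all these partial fillings lie in a fixed compact subset of $X$. In Sections \ref{barriers}, \ref{chord.arc.section}, and \ref{existence}, constants may depend on $F$, $X$, and the choices made above, but not on the partial filling or on its depth.

\section{The construction of barriers}

\label{barriers}

In this section, we show that $d$ is touched from above at each point by a smooth function with uniform bounds. We also show that the corresponding sublevel set lifts to $N$.

\begin{proposition}
\label{sheets}
There are positive constants $B$, $\Lambda_0$, and $r_0$ with the following property. Let $N$ be a partial filling of depth $T \geq T_0$ with $\phi(N) \subset X_1$, and let $p \in N$ satisfy $d(p) \geq \frac{1}{2} T_0$. Then we can find a smooth function $u_p$ on the ball $B_{r_0}(\phi(p))$, and a continuous map $\iota_p$ from $U_p = \{u_p > e^{-BT}\}$ to $N$, such that: \\
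(i) $|Du_p| + |D^2 u_p| + |D^3 u_p| \leq \Lambda_0$, $|Du_p| \geq \Lambda_0^{-1}$, and $\tr_k D^2 u_p \geq \Lambda_0^{-1}$. \\
(ii) $\phi(p) \in U_p$, $\iota_p(\phi(p)) = p$, and $\phi \circ \iota_p = \text{\rm id}$. \\
(iii) $e^{-Bd} \circ \iota_p \geq u_p$, with equality at $\phi(p)$. \\
Moreover, the function $e^{-Bd}$ satisfies $\tr_k D^2 e^{-Bd} > 0$ on the collar $M \times [0,T_0)$.
\end{proposition}

\textbf{Proof.}
Let $t = d(p)$, and let $\gamma = \gamma_x|_{[0,t]}$ be the projection of a minimizing geodesic from $M$ to $p$. We put $a(s) = e^{\kappa(t-s)}$. Given a small vector $\zeta = \zeta^\perp + \tau \gamma'(t)$ at $\gamma(t)$, we extend $\zeta^\perp$ by $\hat{g}$-parallel transport and define
\[W_\zeta(s) = \frac{a(s) \, v(\gamma(t))}{v(\gamma(s))} \, \zeta^\perp(s) + \frac{s\tau}{t} \, \gamma'(s).\]
The vector $W_\zeta(0)$ is tangent to $M$. Let $x_\zeta \in M$ be its image under the exponential map of $M$. Let $Q_\zeta$ be the $\hat{g}$-parallel field along $\gamma$ with $\widehat{\exp}_{\gamma(0)}(W_\zeta(0)+Q_\zeta(0)) = F(x_\zeta)$ and $Q_\zeta = O(|\zeta|^2)$. The curve
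\[c_\zeta(s) = \widehat{\exp}_{\gamma(s)} \Big ( W_\zeta(s) + \Big ( 1-\frac{s}{t} \Big ) \, Q_\zeta(s) \Big ), \qquad s \in [0,t],\]
joins $F(x_\zeta)$ to the point $z = \widehat{\exp}_{\gamma(t)}(\zeta)$. We define $\ell(z)$ to be its length.

This construction depends smoothly on the pair $(x,t)$, which ranges over the compact set $M \times [\frac{1}{2} T_0,T_1]$. Hence, $\ell$ is defined on a ball of uniform size, and its derivatives are uniformly bounded.

At the point $\gamma(t)$, we have $\ell=t$, and the $\hat{g}$-gradient of $\ell$ is $\gamma'(t)$. For a $g$-unit vector $e \perp \gamma'(t)$, the second variation formula gives
\[I(W_e) = \hat{D}^2 \ell(e,e) = D^2 \ell(e,e) - \frac{v'}{v^3} \Big |_{s=t}.\]
We now apply Lemma \ref{index.form} and sum over $k$ orthonormal vectors perpendicular to $\gamma'(t)$. Since $a(t)=1$, the boundary terms at $s=t$ cancel. Using (\ref{curvature}) and (\ref{convexity}), we obtain
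\[-\sum_{i=1}^k D^2 \ell(e_i,e_i) \geq e^{2\kappa t} \, (k\kappa+\delta) - 2k\kappa^2 \int_0^t e^{2\kappa(t-s)} \, ds \geq \delta.\]
If a $k$-plane is nearly perpendicular to $\gamma'(t)$, the trace of $-D^2 \ell$ over it is therefore at least $\frac{\delta}{2}$. On all other $k$-planes, the trace of $d\ell \otimes d\ell$ has a positive lower bound. Consequently, $\tr_k(-D^2 \ell + B \, d\ell \otimes d\ell) \geq \frac{\delta}{2}$ at $\gamma(t)$ if $B$ is large. The function $u_p = e^{-B\ell}$ then satisfies (i) on a ball of uniform size. The same reasoning applies to $e^{-Bd}$ on the collar.

It remains to construct $\iota_p$. We temporarily attach $M \times (-T_0,0]$ to $N$. On this set, we extend $\phi$ by $\gamma_x(s)$ and $d$ by $s$. Then $d$ is a proper, $1$-Lipschitz map to $(-T_0,T)$. Hence, a path in $X$ can be lifted for as long as $d$ stays in a compact subinterval of $(-T_0,T)$ along the lift.

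Let $\eta = \frac{1}{10} T_0$. If $r_0$ is small and $\zeta$ has length less than $r_0$, then $c_\zeta$ has speed at most $2$, and each of the paths $\theta \mapsto c_{\theta\zeta}(s)$, $\theta \in [0,1]$, has length less than $\eta$. For $s \leq t-\eta$, we lift this path starting from the point on the minimizing geodesic where $d=s$. This is possible, since $|d-s| < \eta$ along the lift. The endpoints form a lift of $c_\zeta|_{[0,t-\eta]}$, which starts at $x_\zeta \in M$ and ends at a point where $d > t-2\eta$.

The remaining part of $c_\zeta$ has length at most $2\eta$. Thus, $d > t-4\eta > 0$ along any continuation of the lift. Moreover, $d \leq \ell(z)$ along the lift, since it starts on $M$. If $z \in U_p$, then $\ell(z)<T$, so the whole curve $c_\zeta$ lifts. We define $\iota_p(z) \in N$ to be the endpoint of the lift. This point depends continuously on $z$, and $d(\iota_p(z)) \leq \ell(z)$. This proves (ii) and (iii). \\

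We refer to the map $\iota_p: U_p \to N$ as the \textit{sheet} through $p$. As $\phi$ is a local diffeomorphism, $\iota_p$ is a smooth open embedding.

\begin{corollary}
\label{confinement}
If $N$ is a partial filling of depth $T \geq T_0$ with $\phi(N) \subset X_1$, then $\phi(N) \subset X_0$.
\end{corollary}

\textbf{Proof.}
We only need to consider the setting of Theorem \ref{main.2}. Let $\frac{1}{2} T_0 \leq t < T$, and suppose that the maximum of $\psi \circ \phi$ on $\{d \leq t\}$ is greater than $c$. This maximum is attained at a point $p \notin M$. Since $\Delta \psi>0$, we must have $d(p)=t$. By Proposition \ref{sheets} (iii), the restriction of $\psi$ to $\{u_p \geq e^{-Bt}\}$ has a local maximum at $\phi(p)$. Hence, there is a number $\mu \geq 0$ such that $D\psi + \mu \, Du_p = 0$ at this point, and $D^2 \psi + \mu \, D^2 u_p \leq 0$ on the orthogonal complement of $Du_p$. This is impossible, as $\tr_k(D^2 \psi + \mu \, D^2 u_p) > 0$. \\

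\section{Intersections of two and three barriers}

\label{intersections}

In this section, we work in $\mathbb{R}^{n+1}$ with the Euclidean metric, and all balls are centered at the origin. Given $\Lambda \geq 1$, we denote by $\mathcal{S}$ the set of all smooth functions $u$ on $B_{1/\Lambda}$ satisfying
\[|Du| + |D^2 u| + |D^3 u| \leq \Lambda, \qquad |Du| \geq \Lambda^{-1}, \qquad \tr_{n-1} D^2 u \geq \Lambda^{-1}.\]
The constants in this section depend only on $n$ and $\Lambda$.

\begin{proposition}
\label{three}
Let $u_1,u_2,u_3 \in \mathcal{S}$ and $0 < r < \Lambda^{-1}$. Then there is a point $z \in \bar{B}_r$ such that
\[\min_i u_i(z) \geq \min_i u_i(0) + \frac{r^2}{2n\Lambda}.\]
\end{proposition}

\textbf{Proof.}
The functions $w_i = u_i - \frac{|z|^2}{2n\Lambda}$ satisfy $\tr_{n-1} D^2 w_i > 0$. It suffices to show that $\min_i w_i$ attains its maximum over $\bar{B}_r$ on the boundary. This property is preserved under uniform limits. By Sard's theorem, we may therefore add small constants to the $w_i$, and assume that $0$ is a regular value of each difference $w_i-w_j$, $i \neq j$, and of the map $(w_1-w_2,w_1-w_3)$.

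Suppose that the maximum is attained at an interior point $z_0$. Let $J$ be the set of indices which realize the minimum at $z_0$. Near $z_0$, the set $S$ where the functions $w_i$, $i \in J$, coincide is a submanifold of dimension $n+2-|J| \geq n-1$. No direction at $z_0$ increases all of these functions to first order, so the origin lies in the convex hull of their gradients. In other words, some convex combination $w = \sum_{i \in J} c_i w_i$ has a critical point at $z_0$. Since $w = \min_i w_i$ on $S$ near $z_0$, we conclude that $D^2 w \leq 0$ on $T_{z_0} S$. This contradicts the inequality $\tr_{n-1} D^2 w > 0$. \\

\begin{proposition}
\label{two}
There are positive constants $R_0$ and $C_0$ with the following property. Let $R \leq R_0$, let $u_1,u_2 \in \mathcal{S}$, and put $U = \{u_1>0\} \cap \{u_2>0\}$. Then any two points $p,q \in U \cap \bar{B}_R$ can be joined by a path in $U \cap B_{C_0\sqrt{R}}$. If $u_1=u_2$, the path can be chosen to have length at most $C_0 R$.
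\end{proposition}

\textbf{Proof.}
After subtracting nonnegative constants from $u_1$ and $u_2$, we may assume that $0 < \min \{u_i(p),u_i(q)\} \leq R$ for $i=1,2$. Then $|u_i| \leq 3\Lambda R$ on $\bar{B}_R$. Let $\xi = c_1 \, Du_1(0) + c_2 \, Du_2(0)$ be the shortest convex combination of the two gradients. There are two cases.

\textit{Case 1:} Assume that $|\xi| \geq 6\Lambda \sqrt{R}$. Let $e = \xi/|\xi|$ and $s = 8\Lambda R/|\xi| \leq \frac{4}{3} \sqrt{R}$. By the choice of $\xi$, we have $D_e u_i(0) \geq |\xi|$. Hence, $D_e u_i \geq \frac{1}{2} |\xi|$ on $\bar{B}_{R+s}$. This gives $u_i(z+se) \geq -3\Lambda R + 4\Lambda R > 0$ for all $z \in \bar{B}_R$. The polygonal path with vertices $p$, $p+se$, $q+se$, $q$ therefore lies in $U$, and its length is at most $2R+2s$. If $u_1=u_2$, then $|\xi| \geq \Lambda^{-1}$. For small $R$, we are then in this case, and $s \leq 8\Lambda^2 R$.

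\textit{Case 2:} Assume that $|\xi| < 6\Lambda \sqrt{R}$. We choose coordinates $z = (z',z_{n+1})$ so that the vector $\omega = Du_1(0)-Du_2(0)$ points in the positive $z_{n+1}$-direction. Note that
\[Du_1(0) = \xi + c_2 \, \omega, \qquad Du_2(0) = \xi - c_1 \, \omega.\]
Both gradients have length at least $\Lambda^{-1}$. If $R$ is small, it follows that $D_{n+1} u_1 \geq \frac{1}{2\Lambda}$ and $D_{n+1} u_2 \leq -\frac{1}{2\Lambda}$ on a ball of uniform size. By the implicit function theorem, the set $\{u_1=u_2\}$ is given by a graph $z_{n+1} = f(z')$ on a neighborhood of uniform size. Moreover, $|f(0)| + |Df(0)| \leq CR$ and $|D^2 f| \leq C$.

The function $\min\{u_1,u_2\}$ increases as we move vertically towards this graph. Thus, $p$ and $q$ can be joined in $U$ to $(p',f(p'))$ and $(q',f(q'))$, respectively. It remains to join $p'$ to $q'$ in the set where the function
\[w(z') = u(z',f(z')), \qquad u = c_1 u_1 + c_2 u_2,\]
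is positive. Since $Du(0) = \xi$, we have $|w| \leq CR$ and $|Dw| \leq C\sqrt{R}$ for $|z'| \leq R$. Furthermore,
\[\big | D^2 w(z') - D^2 u(0)|_{\mathbb{R}^n} \big | \leq C \, (\sqrt{R} + |z'|).\]
The $(n-1)$ smallest eigenvalues of $D^2 u(0)|_{\mathbb{R}^n}$ have sum at least $\Lambda^{-1}$. Hence, its \textit{two} largest eigenvalues are at least $\frac{1}{(n-1)\Lambda}$. Let $\Pi \subset \mathbb{R}^n$ be the corresponding two-plane. If $R$ is small, then $D^2 w \geq \frac{1}{n\Lambda}$ on $\Pi$ throughout a ball of uniform size.

Let $s = L\sqrt{R}$. For $|z'| \leq R$ and every unit vector $e \in \Pi$, we obtain
\[w(z'+se) \geq \Big ( -C - CL + \frac{L^2}{2n\Lambda} \Big ) \, R > 0,\]
provided that we first choose $L$ large and then $R_0$ small. The set $Y$ of all these points $z'+se$ is path-connected, because $\Pi$ has dimension $2$. Finally, we choose a unit vector $e \in \Pi$ with $D_e w(p') \geq 0$. By convexity, $w$ is nondecreasing along the segment from $p'$ to $p'+se \in Y$. In the same way, $q'$ can be joined to $Y$. This completes the proof of Proposition \ref{two}. \\

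\section{The chord-arc estimate}

\label{chord.arc.section}

We now combine the results of the previous two sections.

\begin{theorem}[Chord-Arc Estimate]
\label{chord.arc}
There are constants $\rho \in (0,\frac{1}{12} T_0)$ and $C_1$ with the following property. Let $N$ be a partial filling of depth $T \geq T_0$ with $\phi(N) \subset X_1$. If $y,y' \in N$ satisfy $d(y) \geq \frac{3}{4} T_0$ and $\dist_N(y,y') < 3\rho$, then
\[\dist_N(y,y') \leq C_1 \, \dist_X(\phi(y),\phi(y'))^{\frac{1}{2}}.\]
\end{theorem}

\textbf{Proof.}
We use normal coordinates for $g$ centered at $\phi(y)$. Let $\mathcal{A}$ be the open ball of radius $3\rho$ around $y$ in $N$. This set is connected, and $d \geq \frac{1}{2} T_0$ on $\mathcal{A}$. For $p \in \mathcal{A}$, we put $w_p = u_p - e^{-BT}$, so that $U_p = \{w_p>0\}$.

Since $k \leq n-1$, Proposition \ref{sheets} (i) gives $\tr_{n-1} D^2 w_p \geq \Lambda_0^{-1}$. At the point $z$, the Riemannian and Euclidean Hessians of $w_p$ differ by $O(|z|)$. Hence, there is a uniform constant $\Lambda$ such that $w_p \in \mathcal{S}$ for all $p \in \mathcal{A}$, provided that $\rho$ is small. We fix $R \leq R_0$ with $R + C_0 \sqrt{R} < \Lambda^{-1}$. We then choose $\rho$ so small that
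\begin{equation}
\label{choice.of.rho}
|\phi(p)| < \frac{R^2}{2n\Lambda^2}
\end{equation}
for all $p \in \mathcal{A}$. Since $w_p(\phi(p))>0$, this implies $w_p(0) > -\frac{R^2}{2n\Lambda}$.

For $p,q \in \mathcal{A}$, we write $p \approx q$ if the sheets $\iota_p$ and $\iota_q$ agree at some point of $U_p \cap U_q \cap \bar{B}_R$. The set where two sheets agree is open and closed in $U_p \cap U_q$. By Proposition \ref{two}, it follows that
\begin{equation}
\label{agree}
p \approx q \quad \Longrightarrow \quad \text{$\iota_p = \iota_q$ on all of $U_p \cap U_q \cap \bar{B}_R$.}
\end{equation}

The relation $\approx$ is reflexive and symmetric. We claim that it is transitive. Suppose that $p_1 \approx p_2$ and $p_2 \approx p_3$. By Proposition \ref{three}, there is a point $z \in U_{p_1} \cap U_{p_2} \cap U_{p_3} \cap \bar{B}_R$. Using (\ref{agree}), we obtain $\iota_{p_1}(z) = \iota_{p_2}(z) = \iota_{p_3}(z)$. Thus, $p_1 \approx p_3$.

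If $q$ is sufficiently close to $p$, then $q$ lies in the image of $\iota_p$. In this case, $\iota_p(\phi(q)) = q = \iota_q(\phi(q))$, and so $p \approx q$. Hence, the equivalence classes are open. Since $\mathcal{A}$ is connected, we conclude that $y \approx y'$.

If $\phi(y')=0$, then (\ref{agree}) gives $y = \iota_y(0) = \iota_{y'}(0) = y'$. Otherwise, let $r = \Lambda \, (2n \, |\phi(y')|)^{\frac{1}{2}}$. By (\ref{choice.of.rho}), we have $|\phi(y')| \leq r < R$. Moreover, $w_y(0)>0$ and $w_{y'}(0) > -\Lambda \, |\phi(y')| = -\frac{r^2}{2n\Lambda}$. Proposition \ref{three} provides a point $z \in U_y \cap U_{y'} \cap \bar{B}_r$, and (\ref{agree}) gives $\iota_y(z) = \iota_{y'}(z)$.

By the last statement in Proposition \ref{two}, we can join $\phi(y)$ to $z$ in $U_y$, and $z$ to $\phi(y')$ in $U_{y'}$, by paths of length at most $Cr$. Applying $\iota_y$ to the first path and $\iota_{y'}$ to the second, we obtain a path from $y$ to $y'$ of length at most $Cr$. This completes the proof of Theorem \ref{chord.arc}. \\

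\section{Existence of fillings}

\label{existence}

The chord-arc estimate allows us to increase the depth by a definite amount.

\begin{proposition}
\label{extension}
There is a constant $\varepsilon>0$ with the following property. Every partial filling $N$ of depth $T \geq T_0$ with $\phi(N) \subset X_0$ is the subset $\{d<T\}$ of a partial filling $N'$ of depth $T+\frac{\varepsilon}{2}$ with $\phi(N') \subset X_0$.
\end{proposition}

\textbf{Proof.}
We choose $\varepsilon<\rho$ so that $C_1 \sqrt{2\varepsilon} < \rho$. We also require that $\varepsilon$ is less than the injectivity radius at each point $\gamma_x(s)$ with $0 \leq s \leq T_1$, and that the $\varepsilon$-neighborhood of $X_0$ is contained in $X_1$. By Theorem \ref{chord.arc}, any two points $y,y' \in N$ with $d(y) \geq \frac{3}{4} T_0$ and $\dist_N(y,y') < 3\rho$ satisfy
\begin{align}
\dist_X(\phi(y),\phi(y')) < 2\varepsilon \quad &\Longrightarrow \quad \dist_N(y,y') < \rho, \label{gap} \\
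\phi(y) = \phi(y') \quad &\Longrightarrow \quad y=y'. \label{injective}
\end{align}

For each $y \in N$ with $d(y) > T-\varepsilon$, we take a copy $V_y$ of the open ball $B_\varepsilon(\phi(y))$. We form the disjoint union of $N$ and all the balls $V_y$. Each point of this union has an image in $X$. We also assign to it a label in $N$: a point $p \in N$ has the label $p$, and a point of $V_y$ has the label $y$. We identify two distinct points, at least one of which lies in a ball, if they have the same image and their labels have distance less than $\rho$ in $N$. All labels involved in an identification satisfy $d > T-\varepsilon-\rho \geq \frac{3}{4} T_0$.

This defines an equivalence relation. Indeed, if two points are identified with a third, then their labels have distance less than $2\rho$ in $N$, and the images of these labels have distance less than $2\varepsilon$ in $X$. By (\ref{gap}), the labels have distance less than $\rho$. If both points lie in $N$, then they coincide by (\ref{injective}).

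Let $\tilde{N}$ be the quotient. The manifold $N$ and each ball $V_y$ inject into $\tilde{N}$. Two balls are either glued along the whole intersection of their images, or not at all. The manifold $N$ is glued to $V_y$ along the set
\[\{p \in \phi^{-1}(B_\varepsilon(\phi(y))): \dist_N(p,y) < \rho\}.\]
This set is open and disjoint from $M$. By (\ref{gap}), it is also relatively closed in $\phi^{-1}(B_\varepsilon(\phi(y)))$. Consequently, two points which have the same image and are not identified have neighborhoods with no identifications between them. Thus, $\tilde{N}$ is a Hausdorff manifold with boundary $M$. It contains $N$ as an open subset, and $\phi$ extends to an immersion $\tilde{N} \to X$ with image in $X_1$.

Let $\tilde{d}$ denote the distance from $M$ in $\tilde{N}$. The sets $\{d \leq t\}$, $t<T$, are compact, so a path from $M$ of length less than $T$ cannot leave $N$. Hence, $\{\tilde{d}<T\} = N$, and $\tilde{d}=d$ on this set.

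We claim that $N' = \{\tilde{d} < T+\frac{\varepsilon}{2}\}$ is relatively compact in $\tilde{N}$. The level set $\{d = T-\frac{\varepsilon}{4}\}$ is compact, so we can cover it by finitely many balls in $N$ of radius $\frac{\varepsilon}{8}$, with centers $y_1,\hdots,y_m$ in this level set. Consider a path from $M$ of length less than $T+\frac{\varepsilon}{2}$. If it leaves the compact set $\{d \leq T-\frac{\varepsilon}{4}\}$, then its endpoint has distance less than $\frac{7\varepsilon}{8}$ from one of the points $y_i$. It therefore lies in the closed ball of radius $\frac{7\varepsilon}{8}$ in $V_{y_i}$, which is compact. This proves the claim.

It follows that $N'$ is a partial filling of depth $T+\frac{\varepsilon}{2}$. By Corollary \ref{confinement}, its image lies in $X_0$. \\

\textbf{Proof of Theorems \ref{main} and \ref{main.2}.}
We start with the collar $M \times [0,T_0)$ and apply Proposition \ref{extension} repeatedly. After finitely many steps, we obtain a partial filling $N$ of depth $T>T_1$ with $\phi(N) \subset X_0$. By Proposition \ref{depth}, we have $N = \{d \leq T_1\}$. Thus, $N$ is compact, and we have found a filling of $F$.

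To obtain the handle decomposition, we smooth the function $u = e^{-Bd}$ by the method of Richberg \cite{Richberg} (see also \cite{Sha1},\cite{Wu}). On the collar, $u$ is smooth and satisfies $\tr_k D^2 u>0$. Next, let $p$ be a point with $d(p) \geq \frac{1}{2} T_0$. By Proposition \ref{sheets}, we have $u \geq u_p \circ \phi$ on a closed ball of some small radius $r<\frac{1}{4} T_0$ around $p$, with equality at $p$. On this ball, we define
\[w_p = u_p \circ \phi + \tau \, \Big ( \frac{r^2}{2} - \dist_N(p,\cdot)^2 \Big ).\]
If $\tau>0$ is small, then $\tr_k D^2 w_p>0$ and $w_p<1$. Moreover, $w_p>u$ near $p$, and $w_p<u$ on the boundary of the ball.

Finitely many of the sets $\{w_p>u\}$ cover $\{d \geq \frac{1}{2} T_0\}$. We consider the maximum of the corresponding functions $w_p$ and of the restriction of $u$ to $\{d \leq \frac{3}{4} T_0\}$. Each of these functions is strictly less than the maximum along the part of the boundary of its domain which is not in $M$. We may therefore replace the maximum by a regularized maximum, which is smooth, convex, and nondecreasing in each argument. This gives a smooth function $w$ with $\tr_k D^2 w>0$, which agrees with $u$ near $M$ and is less than $1$ in the interior of $N$.

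After a small perturbation in the interior, $w$ is a Morse function. The inequality $\tr_k D^2 w>0$ implies that every critical point has index at most $k-1$. Hence, $N$ is a $(k-1)$-handlebody. \\

\textbf{Proof of Corollary \ref{classification}.}
A filling of a hypersurface in $\mathbb{R}^{n+1}$ is parallelizable, so one implication follows from Theorem \ref{main}. Conversely, let $N$ be a parallelizable $(k-1)$-handlebody with boundary $M$. Let $N^+$ be obtained from $N$ by attaching an open collar. An open, parallelizable $(n+1)$-manifold immerses into $\mathbb{R}^{n+1}$ by a theorem of Hirsch \cite{Hirsch}. We equip $N^+$ with the induced flat metric.

Sha \cite{Sha2} showed that, in any Riemannian manifold, a handle of index at most $k-1$ can be attached to a $k$-convex domain so that the boundary remains $k$-convex. Starting from small round balls, we obtain a $k$-convex domain in $N^+$ which is diffeomorphic to $N$. Its boundary gives the desired immersion. \\

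\section{Hypersurfaces with constant scalar curvature}

\label{rigidity.section}

We finally prove Theorem \ref{rigidity}. Once a filling is available, we can follow the argument of Ros \cite{Ros1} and Montiel-Ros \cite{Montiel-Ros}. We include the details, since our domain is only immersed.

Let $r$ denote the distance from a fixed point in $X$; in the case of the hemisphere, we take this point to be the pole. In the Euclidean, hyperbolic, and spherical cases, respectively, we put
\[v = 1, \; \cosh r, \; \cos r, \qquad Y = r \, \partial_r, \; \sinh r \, \partial_r, \; \sin r \, \partial_r.\]
Then $DY = v \, g$, and the tensor $\mathcal{R}$ associated with $v$ vanishes. The functions $r^2$, $\cosh r$, and $(\cos r)^{-1}$ are proper and have positive definite Hessian on the respective spaces. Hence, Theorem \ref{main.2} applies to $X$ with $k=n-1$.

Suppose that $H_j$ is constant. At a point of $M$ where $r$ is maximal, all principal curvatures are positive for a suitable choice of $\nu$. Hence, $H_j = \alpha^j$ for some $\alpha>0$. Since $M$ is connected, the principal curvatures lie everywhere in the component of $\{H_j>0\}$ which contains the positive cone. On this component, the inequalities
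\begin{equation}
\label{maclaurin}
H_1 \geq H_2^{\frac{1}{2}} \geq \hdots \geq H_j^{\frac{1}{j}} = \alpha
\end{equation}
hold (see \cite{Garding},\cite{Montiel-Ros}). As $j \geq 2$, it follows that $H>0$ and $H^2>|h|^2$. Therefore, $H>\lambda_n$, which means that $M$ is $(n-1)$-convex. By Theorem \ref{main.2}, there is a filling $\phi: N \to X$.

We next derive the Heintze-Karcher inequality on $N$, following \cite{Brendle}. Each point of $N$ lies on a minimizing geodesic from $M$ with respect to $\hat{g} = v^{-2} g$. Along such a geodesic, and up to the cut point, the parallel hypersurfaces are smooth. Let $H$ denote their mean curvature and $J$ their area element relative to $M$, both taken with respect to $g$. Then $J' = -vHJ$. Combining the Riccati equation for $\hat{h}$ with (\ref{conformal.h}) and (\ref{conformal.R}), we obtain $(H/v)' = |h|^2 \geq \frac{1}{n} H^2$. Consequently, $H$ remains positive, and
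\[\Big ( \frac{vJ}{H} \Big )' \leq -\frac{n+1}{n} \, v^2 J.\]
In these coordinates, the volume element of $g$ is $vJ \, ds \, d\mu_M$. The cut locus has measure zero, so integration gives
\begin{equation}
\label{heintze.karcher}
(n+1) \int_N v \leq \int_M \frac{v}{H_1}.
\end{equation}

The Minkowski formula $\int_M v \, H_{j-1} = \int_M H_j \, \langle Y,\nu \rangle$ holds for every closed immersed hypersurface in $X$ (see \cite{Montiel-Ros}). Using (\ref{maclaurin}), the divergence theorem on $N$, and (\ref{heintze.karcher}), we obtain
\begin{align*}
\alpha^{j-1} \int_M v
&\leq \int_M v \, H_{j-1} = \alpha^j \int_M \langle Y,\nu \rangle = (n+1) \, \alpha^j \int_N v \\
&\leq \alpha^j \int_M \frac{v}{H_1} \leq \alpha^{j-1} \int_M v.
\end{align*}
Equality must hold throughout, and so $H_1=\alpha$. By (\ref{maclaurin}), we have $H_1^2 = H_2$, which means that $M$ is totally umbilic. Thus, $F$ is a covering map onto a geodesic sphere. Since $n \geq 2$, it is a diffeomorphism onto that sphere.

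It remains to consider hypersurfaces with constant scalar curvature, for which no normal field is given in advance. By the Gauss equation, $H_2$ is constant. This constant is positive, as we see at a point where $r$ is maximal. Hence, the mean curvature vector vanishes nowhere, and it determines a global unit normal. The assertion now follows from the case $j=2$. This completes the proof of Theorem \ref{rigidity}.

\end{document}
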